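\documentclass[12pt,a4paper]{amsart}
\usepackage[left=26mm, right=26mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\G{{\mathbb G}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\O{{\mathcal O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Xb}{X_{\overline{K}}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\HK}{\mathrm{HK}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
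\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Torsion codimension two cycles over $p$-adic fields]{On the finiteness of torsion codimension two cycles over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chow group of codimension two cycles on a proper smooth scheme $X$ over a $p$-adic field has finite torsion if $H^2(X,\O_X)=0$, with no restriction on the dimension or the reduction of $X$.
For an arbitrary $X$, we prove that the torsion subgroup has finite image in the geometric Chow group.
Earlier approaches require the weight-monodromy conjecture in degree three, together with its $p$-adic and torsion analogues.
We replace these conjectures by the Hodge index theorem on the strata of a semi-stable model.
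\end{abstract}

\maketitle

\section{Introduction}\label{Section:Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\O_K$ and residue field $k$ of $q$ elements.
We fix an algebraic closure $\overline{K}$ and put $G_K:=\Gal(\overline{K}/K)$.
This paper concerns the torsion subgroup $\CH^2(X)_\tor$ of the Chow group of codimension two cycles on a proper smooth scheme $X$ over $K$.

By the work of Bloch and Merkurjev-Suslin, $\CH^2(X)_\tor$ is a quotient of the group
\[
N^1H^3(X,\Q/\Z(2))
\]
of \'etale cohomology classes which vanish on a dense open subset of $X$.
The first step in bounding this group is to bound its image in $H^3(\Xb,\Q/\Z(2))$.
For this purpose one would like to know the following.

\begin{conj}\label{Conjecture:invariants}
The group $H^3(\Xb,\Q/\Z(2))^{G_K}$ is finite.
\end{conj}

In the good reduction case this comes from the Weil conjecture.
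In the bad reduction case, weight $4$ can occur in $H^3$, and one has to know that the monodromy operator does not kill it.
K.~Ito \cite[Proposition 10.7]{Ito} deduced Conjecture \ref{Conjecture:invariants} from Deligne's weight-monodromy conjecture, its $p$-adic analogue, and a torsion analogue which he introduced.
This gives Conjecture \ref{Conjecture:invariants} for surfaces, abelian varieties and quotients of Drinfeld spaces, and its prime-to-$p$ part for set-theoretic complete intersections in smooth projective toric varieties.
It is open for threefolds in general, and it has been carried as a hypothesis in the study of torsion cycles; see for instance the condition {\bf H0} in \cite[Section 3.1]{SaitoSato}.

Our main theorem is that the part of Conjecture \ref{Conjecture:invariants} which is relevant to $\CH^2(X)$ holds for every $X$.

\begin{thm}\label{Theorem:main}
Let $X$ be a proper smooth scheme over $K$. Then the map
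\[
N^1H^3(X,\Q/\Z(2))\to H^3(\Xb,\Q/\Z(2))
\]
has finite image.
In particular, the image of $\CH^2(X)_\tor$ in $\CH^2(\Xb)$ is finite.
\end{thm}

The principal application is the following finiteness theorem.

\begin{thm}[Corollary \ref{Corollary:finite}]\label{Theorem:finite}
Let $X$ be a proper smooth scheme over $K$ with $H^2(X,\O_X)=0$.
Then $\CH^2(X)_\tor$ is finite.
\end{thm}

Over number fields, the corresponding statement is a theorem of Colliot-Th\'el\`ene-Raskind \cite{CR2} and Salberger \cite{Salberger}.
Over $p$-adic fields, it was known for surfaces, and in higher dimension under additional assumptions, such as good reduction, which guarantee Conjecture \ref{Conjecture:invariants}; see \cite{CR, CR2, Salberger, Shuji}.
Theorem \ref{Theorem:finite} removes these assumptions.
It includes the $p$-primary part, and it applies for example to every Calabi-Yau threefold.

For a general $X$, we will show that $\CH^2(X)_\tor$ is, up to finite groups, a subquotient of $H^1(K,\Br(\Xb)(1))$; see Theorem \ref{Theorem:Brauer}.
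We also obtain two criteria for the finiteness of its prime-to-$p$ part (Corollary \ref{Corollary:Brauer} and Corollary \ref{Corollary:Picard}).

\begin{rem}
The hypothesis on $H^2(X,\O_X)$ cannot be dropped: Asakura-Saito \cite{AS} found smooth surfaces $S\subset\PP^3$ over $p$-adic fields with $\CH^2(S)_\tor$ infinite.
The codimension cannot be raised either, since the blow-up of $\PP^4$ along such a surface is a rational fourfold whose $\CH^3$ contains $\CH^2(S)$.
\end{rem}

\begin{rem}
We do not prove the weight-monodromy conjecture in any new case.
We also do not prove Conjecture \ref{Conjecture:invariants}, nor the finiteness of the torsion of $\CH^2(\Xb)^{G_K}$, which is the group studied in \cite[Section 10.2]{Ito}.
Our argument uses in an essential way that the cycles are defined over $K$.
\end{rem}

We explain the idea of the proof of Theorem \ref{Theorem:main}.
We may assume that $X$ has a strictly semi-stable model, whose special fiber $Y$ has components $D_i$.
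Roughly speaking, a class $c$ of degree three on $X$ has a residue of degree two on each $D_i$, and these residues lie in the radical of a certain intersection pairing.
The difficulty in the weight-monodromy conjecture is that no positivity is available for this pairing on transcendental classes.
If $c$ vanishes generically, then its residues have trivial Brauer classes, so they are classes of divisors.
On divisors, the Hodge index theorem determines the radical over $\Q$.
Hence it determines the radical modulo every integer at once, up to a bounded error.
The outcome is that, up to a bounded error, $c$ is the product of a uniformizer and a line bundle on $Y$.
Such a product dies over $\overline{K}$.
For the $p$-primary part, we carry out the argument in log crystalline cohomology, and we use syntomic complexes modulo $p^n$ to keep track of the generic vanishing.

The use of the Hodge index theorem in the weight spectral sequence goes back to Rapoport-Zink \cite{RZ}.
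The closest precedent is the work of T.~Ito \cite{TIto} on threefolds, where the algebraicity of $H^2(D_i)$ is an assumption; see also \cite{BGS} for related statements on cycles under the standard conjectures.
Syntomic cohomology was applied to generically trivial classes by Langer-Saito \cite{LS} and Saito-Sato \cite{SaitoSato}, in order to study the contribution of $H^2(\Xb)$.

The paper is organized as follows.
Section \ref{Section:Preliminaries} recalls the relation between coniveau and torsion cycles, and reduces Theorem \ref{Theorem:main} to the semi-stable case.
In Section \ref{Section:Divisors}, we compute the radical mentioned above.
We prove the prime-to-$p$ part of Theorem \ref{Theorem:main} in Section \ref{Section:prime-to-p}, and the $p$-primary part in Section \ref{Section:p}.
Section \ref{Section:Applications} contains the applications.

\section{Preliminaries}\label{Section:Preliminaries}

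Cohomology is \'etale unless otherwise indicated.
We say that an abelian group is \textit{bounded} if it is killed by a positive integer.
The Kummer class of a unit $u$ is denoted by $\{u\}$.

\subsection{Coniveau and torsion cycles}

For a smooth scheme $X$ over a field, $N^1H^3(X,-)$ denotes the subgroup of classes which vanish at the generic points of $X$.
The following facts are due to Bloch, Bloch-Ogus \cite{BO} and Merkurjev-Suslin \cite{MS}; see \cite[Section 1]{CSS} and \cite{CR}.

\begin{thm}\label{Theorem:Bloch}
Let $F$ be a field of characteristic $0$, and $X$ a smooth scheme of finite type over $F$.
\begin{enumerate}
\item A class in $H^3(X,\Z/n(2))$ belongs to $N^1$ if and only if it vanishes Zariski locally.
In particular, $N^1$ is preserved by pull-back along morphisms of smooth schemes.
\item The map $H^3(F,\Z/n(2))\to H^3(F,\Z/nn'(2))$ is injective for all $n,n'\geq1$.
\item There is an exact sequence, compatible with extensions of $F$,
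\[
0\to H^1_{\mathrm{Zar}}(X,\mathcal{K}_2)/n\to N^1H^3(X,\Z/n(2))\overset{\beta}{\to}\CH^2(X)[n]\to0.
\]
The product of $\cL\in\Pic(X)$ and $u\in F^\times$ is sent by the first map to $\pm\{u\}\cup c_1(\cL)$.
\end{enumerate}
\end{thm}

Passing to the limit, we get a surjection
$\beta\colon N^1H^3(X,\Q/\Z(2))\to\CH^2(X)_\tor$.
Thus the second assertion of Theorem \ref{Theorem:main} follows from the first.
If $F$ is $K$ or $\overline{K}$, then $H^3(X,\Z/n(2))$ is finite, and so every bounded subgroup of $\CH^2(X)$ or of $H^3(X,\Q/\Z(2))$ is finite.

\subsection{Reduction to the semi-stable case}\label{Subsection:reduction}

To prove Theorem \ref{Theorem:main}, we may assume that $X$ is geometrically connected.
We may replace $K$ by a finite extension, $X$ by $X\times\PP^3$, and $X$ by a smooth alteration.
Indeed, in each case the pull-back preserves $N^1$, and it has bounded kernel on $H^3(\Xb,\Q/\Z(2))$.
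By \cite[Theorem 6.5]{deJong}, we may therefore assume that $X$ is the generic fiber of a projective strictly semi-stable scheme $\fX$ over $\O_K$ of relative dimension $d\geq3$.

We keep this assumption in Sections \ref{Section:Divisors}--\ref{Section:p}.
We fix a uniformizer $\varpi$ and an ample line bundle $H$ on $\fX$.
Let $Y$ be the special fiber and $D_1,\dotsc,D_m$ its irreducible components.
We write $D_{ij}$ and $D_{ijl}$ for the intersections of two and three distinct components, and $Y^{(v)}$ for the disjoint union of the $(v+1)$-fold intersections.
All intersection numbers are degrees over $k$.

\section{Divisors on the special fiber}\label{Section:Divisors}

We use the Hodge index theorem in the following form.
Let $Z$ be a connected projective smooth scheme over $k$ of dimension $e\geq2$, with an ample class $H$.
If $x\in\Pic(Z)_\Q$ satisfies $x\cdot H^{e-1}=0$, then $x^2\cdot H^{e-2}\leq0$, and equality holds only if $x$ is numerically trivial.
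Since $k$ is finite, $\Pic(Z)$ is finitely generated, and the last condition means that $x=0$.

We put
\[
A:=\bigoplus_i\Pic(D_i).
\]
In this section, $Z$ runs through the connected components of the schemes $D_{ij}$ with $i<j$.
For $a=(a_i)\in A$ and $Z\subset D_{ij}$, we put
\[
\rho(a)_Z:=a_i|_Z-a_j|_Z\in\Pic(Z),
\]
and we define a symmetric pairing on $A$ by
\begin{equation}\label{equation:pairing}
\langle a,b\rangle:=-\sum_Z\rho(a)_Z\cdot\rho(b)_Z\cdot H^{d-3}.
\end{equation}
Let $r_Z\in A$ be the element whose $i$-th component is $[Z]$, whose $j$-th component is $-[Z]$, and whose other components are zero.
Let $A_0\subset A$ be the subgroup generated by the elements $r_Z$ and the image of $\Pic(Y)$.

\begin{prop}\label{Proposition:radical}
The radical of $\langle\ ,\ \rangle$ on $A_\Q$ is $(A_0)_\Q$.
\end{prop}

\begin{proof}
Let $C^1$ be the space of families $t=(t_Z)_Z$ of rational numbers.
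We regard $t$ as a family of locally constant functions $t_{ij}$ on $D_{ij}$, with $t_{ji}=-t_{ij}$, and we put $(\delta t)_{ijl}:=t_{ij}+t_{jl}+t_{li}$ on $D_{ijl}$.
Let $r(t):=\sum_Zt_Zr_Z$, so that $r(t)_i=\sum_{l\neq i}t_{il}D_{il}$.
Since $\O_\fX(\sum_lD_l)$ is trivial, for $Z\subset D_{ij}$ we have
\begin{equation}\label{equation:triple}
\begin{aligned}
\rho(r(t))_Z&=t_Z\,\O(D_i+D_j)|_Z+\sum_{l\neq i,j}(t_{il}-t_{jl})(Z\cap D_l)\\
&=-\sum_{l\neq i,j}(\delta t)_{ijl}(Z\cap D_l).
\end{aligned}
\end{equation}
The contribution of a component $V$ of $D_{ijl}$ to $\langle r(t),b\rangle$ is thus a multiple of the degree of $(b_i-b_j)+(b_j-b_l)+(b_l-b_i)=0$ on $V$.
Hence $r(t)$ lies in the radical.
So does the image of $\Pic(Y)$, which is killed by $\rho$.

To prove the converse, we consider the auxiliary symmetric form
$B(a,b):=\sum_ia_i\cdot b_i\cdot H^{d-2}$ on $A_\Q$.
It satisfies
\begin{equation}\label{equation:B}
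B(a,r(t))=\sum_Zt_Z\,\bigl(\rho(a)_Z\cdot H^{d-2}\bigr).
\end{equation}
Combining this with (\ref{equation:triple}), we obtain
\begin{equation}\label{equation:Brr}
B(r(s),r(t))=-\sum_V(\delta s)_V(\delta t)_V\,\bigl(V\cdot H^{d-2}\bigr),
\end{equation}
where $V$ runs through the components of the schemes $D_{ijl}$ with $i<j<l$.
This is a negative definite form on $C^1/\Ker\delta$.

Let $a$ be an element of the radical.
We claim that $B(a,r(t))=0$ for every $t\in\Ker\delta$.
Suppose first that $t$ is a coboundary, that is, $t_{ij}=u_i-u_j$ with $u_i\in\Q$.
For $b:=(u_iH|_{D_i})_i$ we have $\rho(b)_Z=t_ZH$, and so $B(a,r(t))=-\langle a,b\rangle=0$.
Suppose next that $t\in\Ker\delta$ is orthogonal to the coboundaries for the positive definite form $\sum_Zs_Zt_Z(Z\cdot H^{d-1})$.
This means that $r(t)_i\cdot H^{d-1}=0$ for every $i$.
By (\ref{equation:Brr}), we also have $\sum_ir(t)_i^2\cdot H^{d-2}=0$.
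The Hodge index theorem on the $D_i$ now gives $r(t)=0$.
Elements of these two kinds span $\Ker\delta$, which proves the claim.

By the claim and (\ref{equation:Brr}), there exists $s\in C^1$ such that $a':=a-r(s)$ satisfies $B(a',r(t))=0$ for all $t\in C^1$.
By (\ref{equation:B}), we have $\rho(a')_Z\cdot H^{d-2}=0$ for every $Z$.
Since $a'$ is still in the radical, we have $\langle a',a'\rangle=0$.
Each $Z$ has dimension $d-1\geq2$, so the Hodge index theorem on the $Z$ gives $\rho(a')=0$.

It remains to show that $\Ker\rho$ is rationally spanned by $\Pic(Y)$.
The resolution
\[
0\to\G_{m,Y}\to\G_{m,Y^{(0)}}\to\G_{m,Y^{(1)}}\to\cdots
\]
gives a spectral sequence with $E_1^{v,w}=H^w(Y^{(v)},\G_m)$ and $E_2^{0,1}=\Ker\rho$.
The cokernel of $\Pic(Y)\to\Ker\rho$ injects into $E_2^{2,0}$, which is finite because $k$ is finite.
\end{proof}

\begin{cor}\label{Corollary:radical}
There is an integer $M_1\geq1$ with the following property.
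If $n\geq1$ and $a\in A$ satisfy $\langle a,b\rangle\equiv0\pmod n$ for all $b\in A$, then $M_1a\in A_0+nA$.
\end{cor}

\begin{proof}
Let $A_1\subset A$ be the radical.
The quotient $A/A_1$ is a non-degenerate lattice; let $\Delta$ be its index in the dual lattice.
The image of $a/n$ lies in the dual lattice, so $\Delta a\in A_1+nA$.
By Proposition \ref{Proposition:radical}, the index $[A_1:A_0]$ is finite, and we can take $M_1=\Delta\cdot[A_1:A_0]$.
\end{proof}

\section{The prime-to-$p$ case}\label{Section:prime-to-p}

In this section, $n$ denotes a positive integer prime to $p$.

\begin{lem}\label{Lemma:special fiber}
There is an integer $M_2\geq1$ which kills $H^3(Y,\Z/n(2))$ for every $n$.
\end{lem}

\begin{proof}
By the spectral sequence of the closed covering $Y=\bigcup_iD_i$, it suffices to bound $H^w(Z,\Z/n(2))$ independently of $n$, for $w\leq3$ and $Z$ projective and smooth over $k$.
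We recall the argument from \cite{CSS}.
By Gabber's theorem \cite{Gabber}, a single integer $e\geq1$ kills the torsion of $H^*(Z_{\overline{k}},\Z_\ell)$ for all $\ell\neq p$.
By Deligne's theorem \cite{WeilI}, the characteristic polynomial $P_w$ of the geometric Frobenius $F$ on $H^w(Z_{\overline{k}},\Q_\ell)$ belongs to $\Z[T]$, is independent of $\ell$, and satisfies $P_w(q^2)\neq0$ for $w\leq3$.
The operator $e^2P_w(F)$ kills $H^w(Z_{\overline{k}},\Z/n)$.
Hence the integer $e^2P_w(q^2)$ kills the kernel and the cokernel of $F-q^2$ on this group.
We conclude by the Hochschild-Serre spectral sequence.
\end{proof}

For $\cL\in\Pic(Y)$, let $\gamma(\cL)\in H^2(\fX,\Z/n(1))$ be the class which corresponds to $c_1(\cL)$ under the proper base change isomorphism.
We use the same symbol for its restriction to $X$.

\begin{prop}\label{Proposition:prime-to-p}
There is an integer $M\geq1$ such that, for every $n$ and every $c\in N^1H^3(X,\Z/n(2))$, we have
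\[
Mc=\{\varpi\}\cup\gamma(\cL)
\]
for some $\cL\in\Pic(Y)$.
\end{prop}

\begin{proof}
We omit the coefficients $\Z/n(2)$ from the notation, and consider the exact sequence
\[
H^3(\fX)\to H^3(X)\overset{\partial}{\to}H^4_Y(\fX)\to H^4(\fX).
\]
The product with the class $[D_i]\in H^2_{D_i}(\fX,\Z/n(1))$ defines a Gysin map
\[
\Gys_i\colon H^2(D_i,\Z/n(1))\to H^4_Y(\fX).
\]
For $a\in A$, we put $\cl(a):=\sum_i\Gys_i(c_1(a_i))$.
This map has the following properties.
\begin{itemize}
\item[(a)] We have $\cl(r_Z)=0$, since $[D_i]\cup[D_j]=[D_j]\cup[D_i]$ in $H^4_{D_{ij}}(\fX)=\bigoplus_{Z\subset D_{ij}}H^4_Z(\fX)$.
\item[(b)] For $\cL\in\Pic(Y)$, we have
$\cl((\cL|_{D_i})_i)=[Y]\cup\gamma(\cL)=\pm\partial(\{\varpi\}\cup\gamma(\cL))$.
\item[(c)] If $\cl(a)$ maps to zero in $H^4(\fX)$, then $\langle a,b\rangle\equiv0\pmod n$ for all $b\in A$.
\end{itemize}
For (c), note that $\O(D_j)|_{D_j}\cong\O(-\sum_{i\neq j}D_{ij})$.
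The restriction of $\cl(a)$ to $D_j$ is therefore the sum over $i\neq j$ of the Gysin images of $c_1(a_i|_{D_{ij}}-a_j|_{D_{ij}})$.
We multiply it by $b_j\cdot H^{d-3}$, take the trace, and sum over $j$.
The result is $\langle a,b\rangle$ modulo $n$.

Now let $c\in N^1H^3(X)$.
It vanishes outside a divisor $E\subset X$.
Let $\overline{E}$ be the closure of $E$ in $\fX$.
Then $S:=\overline{E}\cap Y$ has pure codimension two in $\fX$.
The image of $\partial c$ in
\[
H^4_{Y\setminus S}(\fX\setminus S)=H^4_{Y\setminus S}(\fX\setminus\overline{E})
\]
is zero, so $\partial c$ comes from $H^4_S(\fX)$.
By absolute purity \cite{Fujiwara}, this group is generated by the classes of the irreducible components of $S$.
Each of them is a divisor on some $D_i$.
Hence $\partial c=\cl(a)$ for some $a\in A$.

By (c) and Corollary \ref{Corollary:radical}, we have $M_1a\in A_0+nA$.
By (a) and (b), there exists $\cL\in\Pic(Y)$ such that $M_1c-\{\varpi\}\cup\gamma(\cL)$ is killed by $\partial$.
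This difference comes from $H^3(\fX)\cong H^3(Y)$, so it is killed by $M_2$.
We can take $M=M_1M_2$.
\end{proof}

The class $\{\varpi\}$ vanishes over $\overline{K}$.
Thus $M$ kills the prime-to-$p$ part of the image in Theorem \ref{Theorem:main}, and this part is finite.

\section{The $p$-primary case}\label{Section:p}

A line bundle on $Y$ need not define a class in $H^2(X,\Z_p(1))$, so the argument of Section \ref{Section:prime-to-p} does not apply as it stands.
We will transfer the problem to the special fiber.

We may assume that $K$ contains a primitive $p$-th root of unity, by adjoining it before we apply de Jong's theorem.
After an unramified extension, we may also assume that each $D_i$ is geometrically connected and that $\Pic(D_i)\to\NS(D_{i,\overline{k}})$ is surjective.
We put $W:=W(k)$ and $K_0:=W[1/p]$, and we equip $\fX$ and $Y$ with the log structures defined by the divisor $Y$.

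For a projective system $C=(C_n)_n$ of complexes of \'etale sheaves on a variety $Z$, we put
\[
\HH^w(Z,C):=H^w\bigl(R\varprojlim\nolimits_nR\Gamma(Z,C_n)\bigr).
\]
This group surjects onto $\varprojlim_nH^w(Z,C_n)$.
We say that an element of it is \textit{generically zero} if its image in $H^w(\eta,C_n)$ vanishes for every $n$ and every generic point $\eta$ of $Z$.
If $C$ has a Frobenius endomorphism $\varphi$, we write $\cF(C)$ for the mapping fiber of $p^2-\varphi$ on $C$.

\subsection{The log de Rham-Witt complex}\label{Subsection:dRW}

Let $\widetilde{C}=(W_n\widetilde{\omega}^\bullet_Y)_n$ be the log de Rham-Witt complex of $Y$ over $k$, where $k$ carries the trivial log structure.
It is a projective system of differential graded algebras with a Frobenius endomorphism $\varphi$.
We use the following facts; see \cite{HK}, \cite[Sections 3 and 4]{Mokrane} together with the corrections in \cite{Nakkajima}, and \cite{Matsuue}.

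\begin{itemize}
\item[(W1)] The form $\theta=d\log\varpi$ is closed and satisfies $\varphi\theta=p\theta$.
The quotient $\widetilde{C}/\theta\wedge\widetilde{C}$ computes the Hyodo-Kato cohomology, whose tensor product with $\Q$ we denote by $H^*_\HK$.
The natural map from the log crystalline complex of $Y$ over $W_n$ (with trivial log structure) to this quotient factors through $\widetilde{C}$, compatibly with $\varphi$ and $n$.
\item[(W2)] The complex $\widetilde{C}$ has a finite increasing filtration $P_0\subset P_1\subset\cdots$ by the number of logarithmic poles.
The subcomplex $P_0$ is resolved by
$W_\bullet\Omega^\bullet_{Y^{(0)}}\to W_\bullet\Omega^\bullet_{Y^{(1)}}\to\cdots$.
For $v\geq1$, the Poincar\'e residue gives an isomorphism
\[
\Gr_v:=P_v/P_{v-1}\cong W_\bullet\Omega^\bullet_{Y^{(v-1)}}[-v],
\]
under which $\varphi$ corresponds to $p^v\varphi$.
\item[(W3)] Up to sign, the product with $\theta$ induces the restriction map $P_0\to\Gr_1[1]$, and the alternating restriction map $\rho\colon\Gr_1\to\Gr_2[1]$.
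Up to sign, the connecting maps of $0\to\Gr_1\to P_2/P_0\to\Gr_2\to0$ are the alternating Gysin maps $\rho^*$.
Here $\rho^*$ sends a class on $Z\subset D_{ij}$, $i<j$, to its Gysin image on $D_i$ minus its Gysin image on $D_j$.
\end{itemize}
The two maps $\rho$ and $\rho^*$ are the components of the differential $d_1$ of Mokrane's weight spectral sequence.

For a subquotient $C$ of the filtration, we put $H^w(C):=\HH^w(Y,C)\otimes\Q$.
This is a finite dimensional $K_0$-vector space, on which $\Phi:=\varphi^{[k:\mathbb{F}_p]}$ acts linearly.
By (W2) and \cite{KM}, the space $H^w(P_0)$ has weights $\leq w$, and $H^w(\Gr_v)$ is pure of weight $w+v$ for $v\geq1$.

The next lemma takes the place of the purity argument in Section \ref{Section:prime-to-p}.

\begin{lem}\label{Lemma:algebraic}
Let $D$ be a connected projective smooth scheme over $\overline{k}$, and let $\mathcal{T}$ be the mapping fiber of $p^2-p\varphi$ on $W_\bullet\Omega^\bullet_D$.
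If $u\in\HH^2(D,\mathcal{T})$ is generically zero, then its image in $H^2_\cris(D)\otimes\Q$ belongs to $\NS(D)\otimes\Q_p$.
\end{lem}

\begin{proof}
On $W_\bullet\Omega^j_D$ we have $\varphi=p^jF$.
Thus $p^2-p\varphi$ is equal to $pF(V-1)$ for $j=0$, to $p^2(1-F)$ for $j=1$, and to $p^2(1-p^{j-1}F)$ for $j\geq2$.
The maps $V-1$ and $1-p^{j-1}F$, for $j\geq2$, are automorphisms of pro-sheaves, and $FV=VF=p$.
By \cite[I, 5.7]{Illusie}, the map $1-F$ on $W_\bullet\Omega^1_D$ is an epimorphism of pro-sheaves with kernel
$W_\bullet\Omega^1_{D,\log}\cong(\G_m/p^n)_n$.
It follows that the cohomology pro-sheaves of the cone of
$W_\bullet\Omega^1_{D,\log}[-1]\to\mathcal{T}$
are killed by a power of $p$.
Consequently, the map
\[
\varprojlim\nolimits_nH^1(U,\G_m/p^n)\to\varprojlim\nolimits_nH^2(U,\mathcal{T}_n)
\]
has bounded kernel and cokernel, both for $U=D$ and for the generic point $U=\eta$.

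Hence a non-zero multiple of $(u_n)_n$ comes from a compatible system of classes $b_n\in H^1(D,\G_m/p^n)$ which vanish at $\eta$.
We have the exact sequence
\[
0\to\Pic(D)/p^n\to H^1(D,\G_m/p^n)\to\Br(D),
\]
and $\Br(D)$ injects into $\Br(\eta)$.
Therefore $(b_n)_n$ lies in $\varprojlim_n\Pic(D)/p^n=\NS(D)\otimes\Z_p$.
\end{proof}

\begin{prop}\label{Proposition:HK}
If $s\in\HH^3(Y,\cF(\widetilde{C}))$ is generically zero, then its image in $H^3_\HK$ is zero.
\end{prop}

\begin{proof}
For a space $E$ with an action of $\Phi$, let $E^\circ$ denote the generalized eigenspace for the eigenvalue $q^2$.
The image $x$ of $s$ in $H^3(\widetilde{C})$ satisfies $\varphi x=p^2x$, so it lies in $H^3(\widetilde{C})^\circ$.
The space $H^3(\widetilde{C}/P_1)$ has weights $\geq5$, and $H^3(P_0)$ has weights $\leq3$.
Hence $x$ lifts to an element $x_1\in H^3(P_1)^\circ$, and the residue map
\begin{equation}\label{equation:residue}
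H^3(P_1)^\circ\to H^3(\Gr_1)=\bigoplus_iH^2_\cris(D_i/W)\otimes\Q
\end{equation}
is injective.
Let $y$ be the image of $x_1$ under (\ref{equation:residue}).

We first show that $y=c_1(a)$ for some $a\in A\otimes K_0$.
We work over $\overline{k}$.
By the Dieudonn\'e-Manin classification, $p^2-\varphi$ is surjective on every isocrystal over $\overline{k}$.
Thus the map
\[
\HH^3(Y_{\overline{k}},\cF(\widetilde{C}/P_1))\otimes\Q\to\HH^3(Y_{\overline{k}},\widetilde{C}/P_1)\otimes\Q
\]
is injective.
The image of $s$ in the target vanishes, because $x$ comes from $P_1$.
It follows that, for some $N$, the image of $p^Ns$ in $\HH^3(Y_{\overline{k}},\cF(\widetilde{C}/P_0))$ lifts to an element
\[
u\in\HH^3(Y_{\overline{k}},\cF(\Gr_1))=\bigoplus_i\HH^2(D_{i,\overline{k}},\mathcal{T}).
\]
Since $\widetilde{C}/P_1$ vanishes on the smooth locus of $Y$, the element $u$ is generically zero.
By Lemma \ref{Lemma:algebraic}, its image in $\HH^3(Y_{\overline{k}},\Gr_1)\otimes\Q$ is a linear combination of divisor classes.
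This image differs from $p^Ny$ by the boundary of an element of $\HH^2(Y_{\overline{k}},\widetilde{C}/P_1)\otimes\Q$.
The latter space is a quotient of $\HH^2(Y_{\overline{k}},\Gr_2)\otimes\Q=H^0_\cris(Y^{(1)}_{\overline{k}})\otimes\Q$, so by (W3) the difference is also a linear combination of divisor classes.
Thus $y$ lies in the $W(\overline{k})[1/p]$-span of $c_1(A)$.
Since $y$ is defined over $K_0$, it lies in the $K_0$-span, as claimed.

Next, the class $\theta\wedge x_1\in H^4(P_2/P_0)$ maps to $\pm\rho(y)\in H^4(\Gr_2)$.
By (W3), we get $\rho^*\rho(y)=0$.
For $b\in A$, we multiply the $j$-th component of this equation by $b_j\cdot H^{d-3}$, take the trace, and sum over $j$.
This gives $\langle a,b\rangle=0$.
By Proposition \ref{Proposition:radical}, we conclude that $a\in A_0\otimes K_0$.

Finally, each generator of $A_0$ is, up to sign, the residue of an element of $H^3(P_1)^\circ$ which dies in $H^3_\HK$.
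For $r_Z$, we take the image of the unit class of $Z$ under the connecting map $H^2(\Gr_2)\to H^3(P_1)$.
It dies already in $H^3(P_2)$.
For $\cL\in\Pic(Y)$, we take $\theta\wedge c_1(\cL)$, where $c_1(\cL)\in H^2(P_0)$ is defined by $d\log$ on $\O_Y^\times$.
It dies in $H^3_\HK$ by (W1).
Since (\ref{equation:residue}) is injective, $x_1$ is a $K_0$-linear combination of these elements.
\end{proof}

\subsection{Syntomic complexes}

Let $i\colon Y\to\fX$ and $j\colon X\to\fX$ be the inclusions, and put $\Psi_n:=i^*Rj_*\Z/p^n(2)$.
By proper base change, we have $H^3(Y,\Psi_n)=H^3(X,\Z/p^n(2))$.
Let $\cS=(\cS_n)_n$ be the log syntomic complex of weight two.
Thus $\cS_n$ is the mapping fiber of $p^2-\varphi$, from the second step of the Hodge filtration of the log crystalline complex of $\fX\otimes\Z/p^n$ over $W_n$ to the whole complex.
Restriction to $Y$ and (W1) give a map $\cS\to\cF(\widetilde{C})$.
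There are also the Fontaine-Messing-Kato period maps $\alpha\colon\cS_n\to\Psi_n$, compatible in $n$.
(We identify the modified twist $\Z_p(2)'$ of \cite{CN} with $\Z_p(2)$.)

\begin{thm}[Colmez-Nizio{\l}, Tsuji]\label{Theorem:syntomic}\
\begin{enumerate}
\item For $w\leq2$, the kernel and the cokernel of $\alpha\colon\mathcal{H}^w(\cS_n)\to\mathcal{H}^w(\Psi_n)$ are killed by a power of $p$ which is independent of $n$.
\item If $s\in\HH^3(Y,\cS)$ maps to zero in $H^3_\HK$, then $\alpha(s)$ maps to zero in $H^3(\Xb,\Q_p(2))$.
\end{enumerate}
\end{thm}

\begin{proof}
The assertion (i) is \cite[Theorem 1.1]{CN}.
The assertion (ii) is contained in the construction of the semi-stable comparison isomorphism in \cite[Section 4]{Tsuji}; see also \cite[Sections 3 and 4]{NN}.
Indeed, let $R$ be the $p$-adically completed divided power envelope of $W[T]\to\O_K$, $T\mapsto\varpi$.
Up to a power of Fontaine's period $t$, the comparison isomorphism sends the image of $\alpha(s)$ to the class obtained by extension of scalars from the image $s_R$ of $s$ in
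\[
H^3_\cris(\fX/R)\otimes\Q\cong R\otimes_WH^3_\HK.
\]
We have $\varphi s_R=p^2s_R$, and by assumption $s_R$ lies in the kernel of the specialization $T\mapsto0$.
Since $p^{-2}\varphi$ is topologically nilpotent on this kernel, we get $s_R=0$.
\end{proof}

\begin{lem}\label{Lemma:generic injectivity}
A local section of $\mathcal{H}^3(\Psi_n)$ which vanishes at the geometric generic points is zero.
\end{lem}

\begin{proof}
Since $K$ contains the $p$-th roots of unity, we have $\mathcal{H}^3(\Psi_1)\cong i^*R^3j_*\Z/p(3)$.
By Hyodo's theorem \cite{Hyodo}, this sheaf has a finite filtration whose graded pieces are of the form $\omega^v_{Y,\log}$, $\omega^v_Y/Z^v$, or $\omega^v_Y/B^v$.
Here $\omega^v_Y$ is the locally free sheaf of relative logarithmic differential forms, and $Z^v$ and $B^v$ are the subsheaves of closed and exact forms.
We have $\omega^v_{Y,\log}\subset\omega^v_Y$ and $\omega^v_Y/Z^v\subset\omega^{v+1}_Y$, and the Cartier isomorphism gives $Z^v/B^v\cong\omega^v_Y$.
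Since $Y$ is reduced, the case $n=1$ follows.

For $n>1$, we use the exact sequence
$\mathcal{H}^3(\Psi_1)\to\mathcal{H}^3(\Psi_n)\to\mathcal{H}^3(\Psi_{n-1})$.
By induction, the given section comes locally from a section of $\mathcal{H}^3(\Psi_1)$.
The first map is injective on the generic stalks by Theorem \ref{Theorem:Bloch} (ii).
So the latter section vanishes generically, and hence it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem:main} in the $p$-primary case}

The group $N^1H^3(X,\Q_p/\Z_p(2))$ is of cofinite type, so its maximal divisible subgroup has finite index.
This divisible subgroup is the image of $L\otimes\Q_p/\Z_p$ for some submodule $L\subset H^3(X,\Z_p(2))$.
It suffices to show that every $c\in L$ maps to zero in $H^3(\Xb,\Q_p(2))$.

By Theorem \ref{Theorem:Bloch} (ii), the reduction $c_n$ of $c$ modulo $p^n$ lies in $N^1H^3(X,\Z/p^n(2))$.
For a generic point $\eta$ of $Y$, the group $H^3(\eta,\Psi_n)$ is the cohomology of the fraction field of the Henselization of $\O_{\fX,\eta}$.
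Thus $c_n$ vanishes in it.
For $U=Y$ and for $U=\eta$, we have an exact sequence
\[
0\to H^3(U,\tau_{\leq2}\Psi_n)\to H^3(U,\Psi_n)\to H^0(U,\mathcal{H}^3(\Psi_n)).
\]
By Lemma \ref{Lemma:generic injectivity}, the class $c_n$ belongs to $H^3(Y,\tau_{\leq2}\Psi_n)$, and it vanishes in $H^3(\eta,\tau_{\leq2}\Psi_n)$.

By Theorem \ref{Theorem:syntomic} (i), there is an integer $N$, independent of $n$, such that $p^N$ kills the kernel and the cokernel of
\[
\alpha\colon H^3(U,\tau_{\leq2}\cS_n)\to H^3(U,\tau_{\leq2}\Psi_n)
\]
for $U=Y$ and for $U=\eta$.
We choose $s'_n\in H^3(Y,\tau_{\leq2}\cS_n)$ with $\alpha(s'_n)=p^Nc_n$, and put $s_n:=p^Ns'_n$.
The class $s_n$ does not depend on the choice of $s'_n$, so the $s_n$ form a compatible system.
Moreover, $s_n$ vanishes at every $\eta$, because $s'_n|_\eta$ lies in the kernel of $\alpha$.

Let $s\in\HH^3(Y,\cS)$ be a lift of this system.
It is generically zero and satisfies $\alpha(s)=p^{2N}c$.
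By Proposition \ref{Proposition:HK}, it maps to zero in $H^3_\HK$.
By Theorem \ref{Theorem:syntomic} (ii), the class $c$ maps to zero in $H^3(\Xb,\Q_p(2))$.
Together with Section \ref{Section:prime-to-p}, this proves Theorem \ref{Theorem:main}.
\qed

\section{Applications to Chow groups of codimension two cycles}\label{Section:Applications}

\subsection{Torsion cycles and the Brauer group}

Let $X$ be a geometrically connected proper smooth scheme over $K$.
We put $\Lambda:=\Q/\Z(2)$ and $N:=N^1H^3(X,\Lambda)$.
Let $F^\bullet$ be the filtration on $H^3(X,\Lambda)$ given by the Hochschild-Serre spectral sequence.
Since $K$ has cohomological dimension two, $F^2$ is a quotient of $H^2(K,H^1(\Xb,\Lambda))$.
The Kummer sequence gives an exact sequence of $G_K$-modules
\[
0\to\NS(\Xb)\otimes\Q/\Z(1)\to H^2(\Xb,\Lambda)\to\Br(\Xb)(1)\to0.
\]
We define $\psi$ to be the composite
\[
\psi\colon N\cap F^1\to H^1(K,H^2(\Xb,\Lambda))\to H^1(K,\Br(\Xb)(1)).
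\]

\begin{thm}\label{Theorem:Brauer}
There are subgroups $T_0\subset T_1\subset\CH^2(X)_\tor$ such that $T_0$ is finite, $T_1$ has finite index, and $T_1/T_0$ is a subquotient of $H^1(K,\Br(\Xb)(1))$.
\end{thm}

\begin{proof}
We put $T_1:=\beta(N\cap F^1)$ and $T_0:=\beta(\Ker\psi)$.
Then $T_1/T_0$ is a quotient of the image of $\psi$, and $T_1$ has finite index by Theorem \ref{Theorem:main}.
It remains to show that $T_0$ is bounded.
This part of the argument follows \cite{CR2, Salberger}; we include it for completeness.

By a transfer argument, we may replace $K$ by a finite extension.
So we assume that $\Pic(X)\to\NS(\Xb)$ is surjective.
We also assume that there is a morphism $C\to X$, from a geometrically connected projective smooth curve with a rational point $o$, which is surjective on Albanese varieties.

We have
\[
H^1(K,\NS(\Xb)\otimes\Q/\Z(1))=\NS(\Xb)\otimes K^\times\otimes\Q/\Z.
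\]
Hence $\Ker\psi$ is the sum of $N\cap F^2$ and the image of $\Pic(X)\otimes K^\times\otimes\Q/\Z$.
The latter is killed by $\beta$.
It therefore suffices to show that $N\cap F^2$ is bounded.

Consider first the curve $C$.
The point $o$ gives a decomposition $H^1_{\mathrm{Zar}}(C,\mathcal{K}_2)=K^\times\oplus V(C)$.
By the class field theory of curves over local fields \cite{SaitoCFT}, the group $V(C)$ is the direct sum of a finite group and a divisible group, so that $V(C)\otimes\Q/\Z=0$.
By Theorem \ref{Theorem:Bloch} (iii), the group $N^1H^3(C,\Lambda)$ is thus $K^\times\otimes\Q/\Z$, and it maps isomorphically onto $H^1(K,H^2(C_{\overline{K}},\Lambda))$.
In particular it meets $F^2H^3(C,\Lambda)$ trivially.
The point $o$ also shows that the differential from $H^0(K,H^2(C_{\overline{K}},\Lambda))$ vanishes, so
\[
F^2H^3(C,\Lambda)=H^2(K,H^1(C_{\overline{K}},\Lambda)).
\]
By Theorem \ref{Theorem:Bloch} (i), it follows that every element of $N\cap F^2$ comes from the kernel of
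\[
H^2(K,H^1(\Xb,\Lambda))\to H^2(K,H^1(C_{\overline{K}},\Lambda)).
\]
We have $H^1(\Xb,\Lambda)=\Pic(\Xb)_\tor(1)$, and similarly for $C$.
By Poincar\'e's complete reducibility theorem and the finiteness of $\NS(\Xb)_\tor$, there is a $G_K$-equivariant map $H^1(C_{\overline{K}},\Lambda)\to H^1(\Xb,\Lambda)$ whose composite with the restriction map is multiplication by a positive integer.
This integer kills the above kernel.
\end{proof}

\begin{cor}\label{Corollary:finite}
Let $X$ be a proper smooth scheme over $K$ with $H^2(X,\O_X)=0$.
Then $\CH^2(X)_\tor$ is finite.
\end{cor}

\begin{proof}
Regarding each connected component of $X$ as a scheme over its field of constants, we may assume that $X$ is geometrically connected.
By the exponential sequence over $\mathbb{C}$, the Picard number of $\Xb$ is equal to its second Betti number.
Hence $\Br(\Xb)$ is finite, and so is $H^1(K,\Br(\Xb)(1))$.
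We conclude by Theorem \ref{Theorem:Brauer}.
\end{proof}

\subsection{The prime-to-$p$ torsion}

The next result links the two applications given in \cite{Ito}.
Its hypothesis holds whenever the $\ell$-adic Chern class maps $\Pic(X)\otimes\Q_\ell\to H^2(\Xb,\Q_\ell(1))^{G_K}$ are all surjective; see \cite[Corollary 10.3]{Ito}.

\begin{cor}\label{Corollary:Brauer}
Let $X$ be a geometrically connected projective smooth scheme over $K$.
If the prime-to-$p$ part of $\Br(\Xb)^{G_K}$ is finite, then so is the prime-to-$p$ part of $\CH^2(X)_\tor$.
\end{cor}

\begin{proof}
Let $\ell\neq p$, and let $T_\ell$ be the $\ell$-adic Tate module of $\Br(\Xb)$.
By the hard Lefschetz and Hodge index theorems for singular cohomology, $T_\ell[1/\ell]$ is a self-dual direct summand of $H^2(\Xb,\Q_\ell(1))$.
For all but finitely many $\ell$, the same holds integrally, and the $\ell$-primary part of $\Br(\Xb)$ is $T_\ell\otimes\Q_\ell/\Z_\ell$.

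Let $E$ be either $T_\ell[1/\ell]$, or $T_\ell/\ell$ with $\ell$ sufficiently large.
We have $E^{G_K}=0$ by assumption.
We also have $E(1)^{G_K}=0$ by the weight-monodromy conjecture in degree two and its torsion analogue; see \cite[Theorem 1.3 and Proposition 10.7]{Ito}.
Local duality and the Euler characteristic formula now give $H^1(K,E(1))=0$.
Thus the $\ell$-primary part of $H^1(K,\Br(\Xb)(1))$ is finite for every $\ell\neq p$, and it is zero for all but finitely many $\ell$.
We conclude by Theorem \ref{Theorem:Brauer}.
\end{proof}

Finally, we extend to the semi-stable case a criterion which goes back to Raskind \cite{Raskind} in the case of good reduction.

\begin{cor}\label{Corollary:Picard}
Let $\fX$ be a connected projective strictly semi-stable scheme over $\O_K$, with generic fiber $X$ and special fiber $Y$.
If $\Pic(\fX)\to\Pic(Y)$ has finite cokernel, then the prime-to-$p$ part of $\CH^2(X)_\tor$ is finite.
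\end{cor}

\begin{proof}
Replacing $\fX$ by $\fX\times\PP^3$ does not change the cokernel, so we may assume that the relative dimension is at least three.
Let $e$ be the order of the cokernel.
By Proposition \ref{Proposition:prime-to-p}, for every $n$ prime to $p$ and every $c\in N^1H^3(X,\Z/n(2))$, we have $eMc=\{\varpi\}\cup c_1(\cL)$ for some $\cL\in\Pic(X)$.
This class is killed by $\beta$.
Hence $eM$ kills the prime-to-$p$ part of $\CH^2(X)_\tor$, which is therefore finite.
\end{proof}

\end{document}
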